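\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=28truemm]{geometry}
\usepackage{hyperref}

\title[Non-vanishing with a non-$\mathbb{R}$-Cartier nef part]{Non-vanishing theorem for polarized generalized log canonical pairs with a non-$\mathbb{R}$-Cartier nef part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{note}[thm]{Notation}

\newcommand{\M}{\mathbf{M}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\pe}{\leq_{\rm pe}}
\newcommand{\ve}{\varepsilon}
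\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wdt}{wd}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\rk}{rk}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1.} }

\begin{document}

\begin{abstract}
We remove the $\R$-Cartier hypothesis from Hashizume's non-vanishing theorem for generalized lc pairs with a polarization. This answers his question in every dimension. We also show that the resulting range of coefficients is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\CC$.

Generalized pairs were introduced by Birkar and Zhang \cite{bz}. Such a pair $(X,B,\M)$ is {\em NQC} if $\M$ is a finite $\R_{>0}$-linear combination of b-nef $\Q$-b-Cartier $\Q$-b-divisors. Non-vanishing up to linear equivalence fails for generalized pairs already on elliptic curves, but Hashizume \cite[Theorem 1.1]{has} showed that a polarization restores it. If $(X,B,\M)$ is a projective NQC generalized lc pair, $A$ is ample, and $K_X+B+A+\M_X$ is pseudo-effective, then $K_X+B+A+\alpha\M_X$ is $\R$-linearly equivalent to an effective divisor for $\alpha=1$, and for all $\alpha\geq1$ provided that $\M_X$ is $\R$-Cartier.

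The last hypothesis forces $(X,B)$ to be lc, so it excludes the singularities which only generalized pairs have. Hashizume asked whether it can be removed \cite[Question 5.1]{has}. Our main result gives an affirmative answer. As in \cite[Definition 4.2]{has}, a Weil $\R$-divisor is called pseudo-effective if its sum with any ample $\R$-divisor is $\R$-linearly equivalent to an effective one.

\begin{thm}\label{thm-main}
Let $(X,B,\M)$ be a projective NQC generalized lc pair, and let $A$ be an ample $\R$-divisor on $X$. Assume that $K_X+B+A+t\M_X$ is pseudo-effective for some $t\in[0,1]$. Then for every real number $\alpha\geq t$ there is an effective $\R$-divisor $D_\alpha$ with
$$K_X+B+A+\alpha\M_X\sim_{\R}D_\alpha.$$
If the left hand side is a $\Q$-divisor, the same holds with $\sim_\Q$.
\end{thm}

The case $t<1$ is \cite[Theorem 4.4]{has}, and the new case is $t=1$. We obtain it from a statement without a polarization.

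\begin{thm}\label{thm-good}
Let $(X,B,\M)$ be a projective NQC generalized lc pair which has a good minimal model. Then $K_X+B+\alpha\M_X$ is $\R$-linearly equivalent to an effective $\R$-divisor for every $\alpha\geq1$.
\end{thm}

The special case $K_X+B+\M_X\sim_\Q0$ shows that $-(K_X+B)$ has an effective multiple for every projective lc $\Q$-pair $(X,B)$ with $-(K_X+B)$ nef. This answers \cite[Question 5.2]{has}, as \cite[Theorem 5.3]{has} predicts. The interval $[0,1]$ in Theorem \ref{thm-main} cannot be enlarged.

\begin{thm}\label{thm-sharp}
For every $t>1$ there are a projective generalized lc $\Q$-pair $(X,B,\M)$ of dimension three and an ample $\R$-divisor $A$ such that $K_X+B+A+t\M_X$ is pseudo-effective but not $\R$-linearly equivalent to an effective $\R$-divisor.
\end{thm}

We recall what was known. For $\alpha=1$, Tsakanikas and Xie \cite{tx} strengthened Hashizume's theorem to the existence of a good minimal model. Hu and Liu \cite{huliu} reduced polarized $\Q$-factorial generalized lc pairs to usual lc pairs. Neither result covers $\alpha>1$ when $\M_X$ is not $\R$-Cartier. The anti-canonical case was studied for surfaces in \cite{hanliu}, numerically for threefolds in \cite{lmptx}, under a semi-ampleness hypothesis in \cite{muller}, and for manifolds with smoothly semi-positive anti-canonical bundle in \cite{oa-anti}. Our proof uses two results which are at present preprints: the existence of minimal models for generalized lc $\Q$-pairs \cite{oa-mm} and b-semi-ampleness \cite{bfmt}. We do not remove the NQC hypothesis.

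The proof has two parts. The first is a numerical statement, Theorem \ref{thm-hered}, about all pseudo-effective classes lying below a nef adjoint class. It follows the strategy of the proof of canonical non-vanishing in \cite{oa-ab}, as explained by Cao and P\u{a}un \cite{caopaun}. The projective bundle over $X\times X$ and the study of moving centers on it come from \cite{oa-ab}, and the use of a Wronskian there comes from \cite{caopaun}. We add two ingredients. One is a relative Wronskian, which lifts effective divisors from a fiber to the total space. The other is a second application of the diagonal estimate, which turns a divisor with coefficients of both signs into an effective one. They take the place of abundance, which fails in our situation.

The second part passes from numerical to linear equivalence. We construct an action of an anti-affine group and compare the weights of its torus with log discrepancies. For klt pairs with nef anti-canonical divisor, the action comes from the work of Cao \cite{cao} and its extensions \cite{mw,lixu}, and the role of weights was pointed out by M\"uller \cite{muller}. We need both for lc pairs and in families.

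Section \ref{sec2} contains definitions and tools. Section \ref{sec3} proves the numerical statement, and Section \ref{sec4} constructs the group action. Theorems \ref{thm-main}--\ref{thm-sharp} are proved in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}

\begin{note}
For generalized pairs we follow \cite[Section 2]{has}, and $a(E,\cdot)$ denotes the log discrepancy. Varieties are normal and projective unless the context says otherwise. A {\em model} of $Y$ is a variety birational to $Y$. We identify $\R$-Cartier divisors with their pullbacks by dominant morphisms.

A {\em fibration} $Y\dashrightarrow S$ is a dominant rational map whose geometric generic fiber $F$ is irreducible. We call $F$ {\em the fiber}, and we freely pass to smooth models on which the map is a morphism. As $\overline{\CC(S)}\simeq\CC$, all our results apply to $F$. The symbol $H_S$ denotes a nef and big $\Q$-divisor on a model of $S$.

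We write $D\pe D'$ if $D'-D$ is pseudo-effective. We write $D\preceq D'$, and say that $D'$ {\em dominates} $D$, if $D\pe cD'$ for some $c>0$. Mutual domination is denoted by $\approx$. A class is {\em num-effective} if it contains an effective $\R$-divisor.
\end{note}

\subsection{Known results}

\begin{thm}\label{thm-known}
The following hold.
\begin{enumerate}[(1)]
\item {\rm(\cite{oa-mm}, \cite[Theorem A]{tx})} If $(X,B,\M)$ is a generalized lc $\Q$-pair and $K_X+B+\M_X$ is pseudo-effective, then some $(K_X+B+\M_X)$-MMP ends with a minimal model.
\item {\rm(\cite[Theorem F]{tx})} If $(X,B+A,\M)$ is NQC generalized lc, $A\geq0$ is ample, and $K_X+B+A+\M_X$ is pseudo-effective, then $(X,B+A,\M)$ has a good minimal model.
\item {\rm(\cite[Theorem 1.3]{bz})} There is $m$, depending only on $\dim Y$, such that $|m(K_Y+M)|$ is birational whenever $Y$ is smooth, $M$ is nef and Cartier, and $K_Y+M$ is big.
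\item {\rm(\cite{bfmt})} If $(X,B)$ is an lc $\Q$-pair and $X\to Z$ is a contraction with $K_X+B\sim_{\Q,Z}0$, then the moduli part of the canonical bundle formula is b-semi-ample.
\item {\rm(\cite[Theorem 1.3]{lehmann})} If $Y\to S$ is a contraction and $L$ is pseudo-effective and numerically trivial on the fiber, then $P_\sigma(L)\equiv P_\sigma(g^*D)$ for a smooth model $g\colon Y'\to S'$ and an $\R$-divisor $D$ on $S'$. Here $L=P_\sigma(L)+N_\sigma(L)$ is the Nakayama--Zariski decomposition on $Y'$.
\item {\rm(\cite{hacon})} Let $\mathcal F\neq0$ be a coherent sheaf on an abelian variety $\cA$. Assume that $H^i(\phi^*\mathcal F\otimes\Theta)=0$ for all $i>0$, all isogenies $\phi\colon\cA'\to\cA$ and all ample $\Theta$ on $\cA'$. Then the Fourier--Mukai transform of the derived dual of $\mathcal F$ is, up to shift, a sheaf $\widehat{\mathcal F}$, and $H^0(\mathcal F\otimes P)\neq0$ for some $P\in\Pic^0(\cA)$.
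\end{enumerate}
\end{thm}

Let $D$ be pseudo-effective on a smooth $Y$. Its {\em width} $\wdt(D)$ is the largest $m$ such that $D-mE_y$ is pseudo-effective on the blow-up of a very general point $y$. The width is monotone for $\pe$ and upper semicontinuous.

\begin{lem}\label{lem-cp}
Let $(Y,B)$ be a log smooth lc $\Q$-pair of dimension $n$, let $M$ be a nef $\Q$-divisor, and assume that $G=K_Y+B+M$ is pseudo-effective.
\begin{enumerate}[(1)]
\item Every line bundle $\cL\subset\Omega^1_Y(\log\lfloor B\rfloor)^{\otimes i}$ satisfies $\cL\pe iG$.
\item At a very general point, every nonzero section of $(\Omega^1_Y)^{\otimes i}(Q)$ vanishes to order at most $2^n\wdt(Q+iG)$.
\end{enumerate}
\end{lem}

\begin{proof}
Maximal slopes with respect to movable curve classes are additive in tensor products \cite{gkp}, and movable classes detect pseudo-effectivity \cite{bdpp}. Add to $B$ a general $\Q$-divisor in the class of $M$ plus a small ample divisor. By \cite[Theorem 1.3]{cp}, all quotients of the orbifold cotangent bundle have nonnegative degree on movable classes. Its maximal slope is thus at most its degree, and (1) follows.

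For (2), suppose first that a section of $\Omega^p_Y(Q)$ vanishes to order $a$ at a very general point. Then there is an algebraic family of sections $\sigma_y$ of $\Omega_Y^p(Q_y)$, with $Q_y\equiv Q$, vanishing to order $a$ at a varying general point $y$. Let $\mathcal G\subset\Omega^p_Y$ be the saturated subsheaf which they span, of rank $r\leq2^n$. For general $y_2,\dots,y_r$, the section $\sigma_y\wedge\sigma_{y_2}\wedge\dots\wedge\sigma_{y_r}$ gives a divisor in the class $\det\mathcal G+rQ$ with multiplicity at least $a$ at $y$. By (1) we get $a\leq2^n\wdt(Q+pG)$.

Let $\pi$ be the blow-up of a very general point, with exceptional divisor $E$. We have shown that $2^n\cL+aE\pe2^npG$ whenever $\pi^*\cL(aE)\subset\pi^*\Omega^p_Y$. For a movable class $\beta$, put $\beta'=\beta+(2^n-1)\pi^*\pi_*\beta$. Then $\pi^*\Omega^1_Y$ has maximal $\beta'$-slope at most $2^nG\cdot\beta$. Hence an inclusion $\cO(mE-Q)\subset\pi^*(\Omega_Y^1)^{\otimes i}$ gives $(2^n(Q+iG)-mE)\cdot\beta\geq0$ for all $\beta$.
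\end{proof}

\subsection{Domination of nef divisors}

Let $N$ be a nef $\Q$-divisor on a smooth $n$-fold $Y$, with numerical dimension $\nu=\nu(N)$. If $\nu<n$, we choose a nef and big $\Q$-divisor $A$ and put
$$\gamma=N^\nu A^{n-\nu-1}.$$
A pseudo-effective divisor $D$ is {\em null} if $D\cdot\gamma=0$.

\begin{lem}\label{lem-dom}
Let $G$ be nef.
\begin{enumerate}[(1)]
\item If $\nu<n$, the conditions $G\cdot\gamma=0$, $G\preceq N$ and $\nu(N+G)=\nu$ are equivalent. If $G\approx N$, then $G^\nu A^{n-\nu-1}$ is a positive multiple of $\gamma$.
\item For a fibration $Y\to S$ with fiber $F$ we have $\nu(N+H_S)=\nu(N|_F)+\dim S$. In particular, $H_S\preceq N$ and $G|_F\preceq N|_F$ imply $G\preceq N$.
\end{enumerate}
\end{lem}

\begin{proof}
If $G\cdot\gamma=0$, then $G\cdot(wN+A)^{n-1}=O(w^{\nu-1})$, while $(wN+A)^n\asymp w^\nu$. By Siu's inequality \cite[Theorem 2.2.15]{laz}, $wN+A-cwG$ is big for a fixed $c>0$ and all large $w$. So $G\preceq N$. The other implications are clear.

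Let $G\approx N$, and let $\beta$ be a product of $A^{n-\nu-1}$ and $\nu-1$ factors equal to $N$ or $G$. The form $(D,D')\mapsto DD'\beta$ has exactly one positive eigenvalue, and it vanishes on the span of $N$ and $G$. For a suitable $c>0$, the isotropic vector $G-cN$ is orthogonal to the positive vector $N+A$. Hence $G\beta=cN\beta$. Replacing the factors one at a time proves (1).

In (2), the inequality $\geq$ is clear. Filtering sections by their order along a general fiber gives $\vol(N+H_S+\delta A)\leq C\vol((N+\delta A)|_F)$ for $0<\delta<1$, which proves $\leq$.
\end{proof}

\begin{defn}
There is a birationally unique fibration $Y\dashrightarrow S$ with $H_S\preceq N$ and $\dim S$ maximal, since any two fibrations with $H_S\preceq N$ are dominated by a third. We call it the {\em reduction} of $N$. We say that $N$ is
\begin{itemize}
\item {\em thin} if the base of its reduction is a point;
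\item {\em of adjoint type} if it descends to a $\Q$-factorial terminal model $X$ with $\pm K_X\preceq N$;
\item {\em tame} if $N\equiv0$, or if $N\preceq N'$ for some thin $N'$ of adjoint type.
\end{itemize}
Let $\cD(N)\subset N^1(Y)_\R$ be the span of the nef $\Q$-divisors and the prime divisors dominated by $N$. These spaces are compatible with pullbacks and with restriction to fibers. We call $N$ {\em hereditary} if, on every smooth model to which $N$ descends, every pseudo-effective class in $\cD(N)$ is num-effective.
\end{defn}

\begin{lem}\label{lem-adj}
The following hold.
\begin{enumerate}[(1)]
\item If $K_Y+tN$ is pseudo-effective for no $t$, then $N$ is the pullback of a nef $\Q$-divisor by a fibration with positive-dimensional fiber.
\item Otherwise there is $N^\sharp$ of adjoint type with $N\preceq N^\sharp\pe K_Y+tN$ for some $t$. If moreover $\nu<n$ and $K_Y\cdot\gamma\leq0$, then $N$ is of adjoint type.
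\item If $N$ is of adjoint type, so is every nef $\Q$-divisor $N'\approx N$. The model $X$ can be chosen so that finitely many given nef $\Q$-divisors $\Lambda_i\preceq N$ descend to it.
\item The restriction of $N$ to the fiber of its reduction is thin. It is of adjoint type if $N$ is.
\end{enumerate}
\end{lem}

\begin{proof}
Assume that $N$ is Cartier, and run a $(K_Y+tN)$-MMP with $t>2n$. By the bound on lengths of extremal rays, all its contractions are $N$-trivial. So it is a $K_Y$-MMP and $N$ descends. A Mori fiber space gives (1). On a minimal model $X$, put $N^\sharp=K_X+(t+1)N$. If $K_Y\cdot\gamma\leq0$, then $N^\sharp\preceq N$ by Lemma \ref{lem-dom}. This proves (2).

For (3), take $A$ ample on $X$ and apply (2) to $N'$, or to $N+\sum\Lambda_i$, using Lemma \ref{lem-dom}~(1). In the latter case the MMP is trivial for every $\Lambda_i$.

By uniqueness, the reduction of $N|_F$ in (4) is defined over $\CC(S)$. It is trivial by Lemma \ref{lem-dom}~(2). Suppose that $N$ is of adjoint type. Let $\pi\colon X'\to X$ be the normalized graph of $X\dashrightarrow S$, and let $H$ be ample on $S$. Then $\pi^*\pi_*H-H$ is effective, is dominated by $N$, and contains all $\pi$-exceptional divisors. So on a resolution of $X'$ the canonical divisor is dominated by $N$, up to divisors exceptional over $X'$. Now restrict to $F$ and apply (2) with $A$ ample on $X'$.
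\end{proof}

\begin{lem}\label{lem-null}
Assume that $n>0$, that $N$ is thin, that $K_Y+tN$ is pseudo-effective for some $t$, and that $K_Y\cdot\gamma=0$. Then rational functions with null poles are constant. The rational $1$-forms with null poles form a space of dimension at most $n$, and so do the rational vector fields with null poles. There are only finitely many null prime divisors.

In particular, a tame divisor dominates only finitely many prime divisors on each smooth model.
\end{lem}

\begin{proof}
The first assertion follows from Lemma \ref{lem-dom}~(1), applied to the mobile part of a pencil. By Lemma \ref{lem-cp}, line bundles in $\Omega^p_Y$ and in $\bigwedge^pT_Y=\Omega_Y^{n-p}(-K_Y)$ have nonpositive degree on $\gamma$. So a rational section of these bundles with null poles has null divisorial zeros. By Cramer's rule, $\CC$-independent forms or vector fields with null poles are therefore $\CC(Y)$-independent. Finally, every homological relation among null prime divisors is the residue of a logarithmic $1$-form.
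\end{proof}

\subsection{Linear systems}

For a space of sections $V$, let $V(z,m)$ be the subspace of those vanishing to order at least $m$ at $z$. The next lemma is the differentiation argument of \cite{ekl}.

\begin{lem}\label{lem-ekl}
Let $V$ be a finite-dimensional space of sections of a line bundle on a smooth quasi-projective $d$-fold $Z$. Assume that, for general $z$, we have $V(z,2^dm)\neq0$ and $z$ is not an isolated base point of $V(z,m)$. Then $Z$ has a fibration whose general fiber $W$ satisfies $0<\dim W<d$ and is a component of the base locus of a subspace of $V$ vanishing to order at least $m$ along $W$. Automorphisms preserving $V$ permute the fibers.
\end{lem}

\begin{proof}
Let $B(z,l)$ be the base locus of $V(z,l)$. For some $l=2^im$ with $i<d$, the sets $B(z,l)$ and $B(z,2l)$ have the same dimension at $z$. Let $W_z\ni z$ be a common component of this dimension. If we differentiate a family of sections in $V(z,2l)$ at most $l$ times with respect to $z$, we obtain sections in $V(z,l)$. Hence $V(z,2l)$ vanishes to order at least $l$ along $W_z$ \cite[Proposition 2.3]{ekl}. So for general $z'\in W_z$ we have $B(z',l)\subset B(z,2l)$, and the latter set coincides with $W_z$ near $z'$. Thus $W_{z'}$ is unique and equal to $W_z$. The map $z\mapsto[W_z]$ is the required fibration.
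\end{proof}

\begin{lem}\label{lem-center}
Let $M$ be an ample $\Q$-divisor on a $\Q$-factorial $d$-fold $Z$. Let $W$ be a subvariety of codimension $r$ meeting the smooth locus. Assume that $W$ is a component of the base locus of a subsystem of $|kM|$ vanishing to order at least $kl$ along $W$. Then $l^rM^{d-r}\cdot W\leq M^d$. On the normalization of $W$, the divisor $(K_Z+\frac rlM)|_W-K_W$ is the pushforward of a pseudo-effective divisor on a resolution.
\end{lem}

\begin{proof}
The inequality is B\'ezout's theorem. By averaging general members of the subsystem, we make $W$ an lc center of a divisor in the class $cM$ with $c\leq r/l$. Adjunction \cite[Theorem 1.2]{fh} writes $(K_Z+cM)|_W-K_W$ as an effective divisor plus the trace of a nef b-divisor.
\end{proof}

\begin{lem}\label{lem-width}
If $N$ is thin and $n>0$, then $\wdt(N)=0$.
\end{lem}

\begin{proof}
Suppose that $\wdt(N)>0$. Take $N$ Cartier and $A$ ample Cartier, and put $H=wN+A$. Then $H^n=O(w^\nu)$ with $\nu<n$, while $\wdt(H)\asymp w$. For large $w$, Lemmas \ref{lem-ekl} and \ref{lem-center} give a fibration $Y\dashrightarrow S$ with $r=\dim S>0$ and $w^rH^{n-r}\cdot W=O(w^\nu)$. Since $H^{n-r}\cdot W\geq w^{\nu(N|_W)}$, we get $r+\nu(N|_W)\leq\nu$. Then $H_S\preceq N$ by Lemma \ref{lem-dom}, a contradiction.
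\end{proof}

\begin{lem}\label{lem-wronsk}
Let $f\colon Y\to S$ be a fibration of smooth varieties with $\dim F>0$, and put $\mathcal F=\ker df$. Let $Q$ be a Cartier divisor, let $\cV\subset f_*\cO_Y(Q)$ have rank $r>0$, and put $m=\lfloor\wdt(Q|_F)\rfloor$. Then there are $i\leq rm$, a line bundle $\cL\subset(\mathcal F^{\otimes i})^*$, and a divisor
$$D\sim rQ+\cL-f^*\det\cV$$
with the following properties. The negative part of $D$ is $f$-exceptional, and it is zero if $\cV$ is locally free. For every prime divisor $E\subset F$ and every basis $s_1,\dots,s_r$ of $\cV$ on $F$, we have $\ord_ED\geq\sum_b\ord_Es_b-rm$.
\end{lem}

\begin{proof}
Outside codimension two, the $m$-jets of $Q$ along the foliation $\mathcal F$ form a vector bundle $J$ with graded pieces $S^j\mathcal F^*(Q)$, $j\leq m$. By the choice of $m$, the map $f^*\cV\to J$ is generically injective. Take its $r$-th exterior power, and then the first nonzero component for the induced filtration of $\bigwedge^rJ$. Saturating the image gives $\cL$ and $D$. The last inequality holds because taking $m$-jets lowers the order along $E$ by at most $m$.
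\end{proof}

If $\mathcal F(A_0)$ is globally generated, then $\cL\pe iA_0$. We will also use the following consequence of Riemann--Roch. If $Q$ is relatively ample and $d=\dim F$, then
\begin{equation}\label{eq-rr}
\lim_{k\to\infty}\frac{c_1(f_*\cO(kQ))}{k\rk f_*\cO(kQ)}=\frac{f_*(Q^{d+1})}{(d+1)\,Q^d\cdot F}\quad\text{in }N^1(S)_\R.
\end{equation}

\subsection{Anti-affine groups}

An algebraic group $G$ is {\em anti-affine} if $\cO(G)=\CC$. Such a group is connected and commutative, and it has no nontrivial homomorphism to an affine group. Every connected algebraic group $G$ has an anti-affine subgroup mapping onto the abelian variety $G/G_{\rm aff}$. See \cite{brion}.

\begin{lem}\label{lem-mu}
Let $Y$ have rational singularities and Albanese morphism $a\colon Y\to\cA$. Let an anti-affine group $G$ act on $Y$, transitively on $\cA$. Then $a^*$ has a left inverse $\mu\colon N^1(Y)_\Q\to N^1(\cA)_\Q$ with the following properties.
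\begin{enumerate}[(1)]
\item A line bundle $L$ has $\mu(L)=0$ if and only if $g^*L\simeq L$ for all $g\in G$.
\item An $a$-nef class $L$ is nef if and only if $\mu(L)$ is nef.
\item If $D\geq0$, then $\mu(D)$ is nef, and it is zero if and only if $D$ is $G$-stable.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that the action is faithful. Then $G\to\cA$ has affine kernel by the Nishi--Matsumura theorem, so a closed orbit is isogenous to $\cA$. Let $\mu$ be restriction to this orbit. This restriction detects the homomorphism $g\mapsto g^*L\otimes L^{-1}\in\Pic^0(Y)$, which gives (1).

If $\mu(L)=0$, then $a_*L$ is translation invariant. It is therefore a successive extension of numerically trivial line bundles \cite{mukai}. So such an $L$ is nef if it is $a$-ample, and (2) follows. Also, if $L+a^*\eta$ has a section, then $\eta$ is num-effective and hence nef. This gives the first part of (3). If $\mu(D)=0$, then $G$ acts on the projective space $|D|$, and the action is trivial.
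\end{proof}

\section{Numerical non-vanishing below a nef divisor}\label{sec3}

We will use the following remark. If a pseudo-effective class $L$ dominates a prime divisor $E$, subtract the largest multiple of $E$ which keeps it pseudo-effective. This lowers the dimension of the smallest face of the pseudo-effective cone containing $L$. So after finitely many subtractions $L$ dominates no member of a prescribed set of prime divisors. The process preserves $\cD(N)$.

\begin{prop}\label{prop-desc}
Let $Y\to S$ be a fibration of smooth varieties with $d=\dim F>0$. Let $N$ be a nef $\Q$-divisor on $Y$ such that $N|_F$ is tame and hereditary, and let $L\in\cD(N)$ be pseudo-effective.
\begin{enumerate}[(1)]
\item The class $L+\delta H_S$ is num-effective for every $\delta>0$.
\item There is a nef $\Q$-divisor $N_S\preceq N$ on a model of $S$ such that $L$ is num-effective if $N_S$ is hereditary.
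\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $L$ dominates no horizontal prime divisor on $Y$.

\step{1} We prove that $L|_F\equiv0$. Suppose not, and let $A$ be ample. Apply Demailly's approximation \cite{dem} to a positive current in the class $L$. For every $\delta>0$ we obtain a smooth model $\pi\colon Y_\delta\to Y$ and $G_\delta\geq0$ such that $L-G_\delta$ is pseudo-effective and $L+\delta A-G_\delta$ is nef and big. The divisor $\pi_*G_\delta$ is vertical. As $N|_F$ is hereditary, $(L-G_\delta)|_F\equiv D_\delta\geq0$, and then $\pi_*D_\delta\equiv L|_F$. By Lemma \ref{lem-null}, there are a prime divisor $E\subset F$ and $c>0$ with $\ord_ED_\delta\geq c$ for a sequence $\delta\to0$.

Choose an ample $\Q$-divisor $Q$ on $Y_\delta$ so close to $L+\delta A-G_\delta$ that $Q|_F-cE$ is big and $Q\pe L+2\delta A$. For large divisible $k$, global sections of $kQ$ give a free subsheaf $\cV$ of full rank in its direct image. A basis of $H^0(F,kQ)$ adapted to $\ord_E$ has average order at least $kc/(d+2)$ \cite[Lemma 2.6]{bj}. Put $\omega_\delta=\wdt((L+2\delta A)|_F)$. Lemma \ref{lem-wronsk}, pushed forward to $Y$, gives
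$$\Bigl(\frac c{d+2}-\omega_\delta\Bigr)\overline E\pe L+2\delta A+\omega_\delta A_0.$$
Here $\overline E$ is the horizontal prime divisor determined by $E$, and $A_0$ is independent of $\delta$. By Lemma \ref{lem-width} we have $\omega_\delta\to0$. So $L$ dominates $\overline E$, a contradiction.

\step{2} Write $L$ as a combination of generators of $\cD(N)$. Take an equidimensional model $X'\to S'$ of $Y\to S$, with $S'$ smooth and with the same generic fiber, on which the horizontal prime divisors among these generators are also equidimensional. Let $g\colon Y'\to S'$ be a resolution of $X'$. For sufficiently high models, Theorem \ref{thm-known}~(5) gives
\begin{equation}\label{eq-leh}
L\equiv g^*D+E_1-E_2,\qquad E_1=N_\sigma(L),\quad E_2=N_\sigma(g^*D).
\end{equation}
Replacing $D$ by $P_\sigma(D)$, we may assume that $E_2$ is $g$-exceptional, and hence exceptional over $X'$. The divisor $E_1$ is vertical and dominated by $N$. Since $D+\delta H_S$ is big, (1) follows. Moreover, $L$ is num-effective if $D$ is.

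\step{3} Let $A$ now be ample on $X'$, put $\nu'=\nu(N|_F)$, and define
$$\Phi(G)=g_*(G\cdot N^{\nu'}\!A^{d-\nu'}),\qquad N_S=\Phi(N).$$
The map $\Phi$ preserves pseudo-effectivity, and it sends vertical effective divisors to effective divisors. Curves on $S'$ pull back to effective cycles under equidimensional morphisms. So $\Phi$ sends nef divisors on $X'$, and the chosen horizontal prime divisors, to nef divisors. Applying $\Phi$ to \eqref{eq-leh} therefore shows that $D\in\cD(N_S)$.

It remains to prove that $N_S\preceq N$. Apply Lemma \ref{lem-wronsk} to the whole direct image of $k(wN+A)$, divide by $rk$, and let $k\to\infty$. The limit \eqref{eq-rr} is the sum of $cwN_S$ and a nef class, with $c>0$ independent of $w\geq1$. Form $\gamma$ from $N$ and $A$. It has degree zero on $g$-exceptional divisors, so
$$cw\,N_S\cdot\gamma\leq A\cdot\gamma+\wdt\bigl((wN+A)|_F\bigr)A_0\cdot\gamma=o(w).$$
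Thus $N_S\cdot\gamma=0$, and Lemma \ref{lem-dom} completes the proof.
\end{proof}

\begin{thm}\label{thm-hered}
Every tame divisor is hereditary.
\end{thm}

\begin{proof}
We use induction on the dimension $n$. We may assume that $N$ is thin and of adjoint type, and that $0<\nu<n$. Let $L\in\cD(N)$ be pseudo-effective on a smooth model $Y$. It is a combination of nef $\Q$-divisors $\Lambda_i\preceq N$ and prime divisors dominated by $N$. By Lemma \ref{lem-adj}~(3), we may assume that $Y$ dominates a $\Q$-factorial terminal model $X$ on which $N$ and the $\Lambda_i$ are Cartier and $\pm K_X\pe tN$. We form $\gamma$ with an ample Cartier divisor $A$ on $X$. Then Lemma \ref{lem-null} applies to $Y$.

\step{1} We reduce to the case where the following holds.
\begin{itemize}
\item[$(*)$] For every fibration on $Y$ with $0<\dim F<n$, we have $N|_F\not\equiv0$, and $K_F+sN$ is big for $s\gg0$.
\end{itemize}

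First, let $Y\dashrightarrow S$ be a fibration with $\dim S<n$, and let $N_S\preceq N$ be a nef $\Q$-divisor on $S$. We show by induction on $\dim S$ that $N_S$ is hereditary. If $K_S+sN_S$ is never pseudo-effective, use Lemma \ref{lem-adj}~(1) and Proposition \ref{prop-desc}~(2). Otherwise, $K_S\cdot\gamma\leq0$ by Lemma \ref{lem-cp}, so $N_S^\sharp\preceq N$. Then $N_S^\sharp$ is thin and $N_S$ is tame, so the induction on $n$ applies.

By Proposition \ref{prop-desc}~(2), we are therefore done if $N$ is tame on the fiber of some fibration with $0<\dim F<n$. Suppose that $K_F+sN$ is never big for a fibration $Y\to S$ with $0<\dim F<n$. Then $K_Y+s(N+H_S)$ is never big. So either Lemma \ref{lem-adj}~(1) applied to $N+H_S$, or the reduction of $(N+H_S)^\sharp$, gives a fibration of the kind just treated. Hence we may assume $(*)$.

For $F$ as in $(*)$, the MMP in the proof of Lemma \ref{lem-adj} shows that $K_F+2nN$ is pseudo-effective. So $K_F+(2n+1)N$ is big. By Theorem \ref{thm-known}~(3), the mobile part $P$ of $|m(K_F+(2n+1)N)|$ is big for a bounded $m$, and $N\cdot P^{\dim F-1}\geq1$. Thus
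\begin{equation}\label{eq-vol}
\vol(K_F+sN)\geq c\,(s-2n-1)\qquad(s\geq2n+1).
\end{equation}

From now on, $c$ and $C$ denote positive constants depending only on $n$. Put
$$H=wN+A,\qquad\ve=(H^n)^{1/n}\asymp w^{\nu/n}.$$
Then $\ve\to\infty$ and $\ve/w\to0$ as $w\to\infty$. We will choose a large $\rho$, then a large integer $w$, and then a large divisible $k$. The constants in $O(\cdot)$ and $\asymp$ may depend on $\rho$, but not on $w$ or $k$. Orders of vanishing are rounded to integers without comment.

\step{2} Let $Z_0$ be $X$ or $\mathbb P_X(\cO\oplus\cO(\Lambda_i))$. Let $M_0$ be ample on $Z_0$, with $M_0-H$ nef and $\vol(M_0)=O(\ve^{\dim Z_0})$, and let $l\asymp\ve$. We claim the following.
\begin{itemize}
\item[$(**)$] For $w\gg0$, a subvariety $W$ through a very general point which satisfies the hypothesis of Lemma \ref{lem-center} for $(M_0,l)$ is not generically finite over a general fiber $F$ as in $(*)$.
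\end{itemize}
Indeed, $K_{Z_0}+sN\pe M_0/l$ for $s=w/l-t$. So Lemma \ref{lem-center} shows that $\vol(K_W+sN)=O(1)$ on a resolution of $W$. Since $s\to\infty$, this contradicts \eqref{eq-vol}.

Call an $\R$-divisor $H'$ on $Y$ {\em admissible} if $H'-H$ is pseudo-effective, null, and $O(w)$ in $N^1(Y)_\R$. Then $H'\cdot H^{n-1}=O(H^n)$. Siu's inequality, applied to the mobile parts of multiples of $H'$, gives $R=O(1)$ such that $RH-P_\sigma(H')$ is big. So multiplication by a rational section embeds $H^0(Y,\lfloor kH'\rfloor)$ in $H^0(X,kRH)$. In particular, $\ve':=\vol(H')^{1/n}\asymp\ve$.

Some section of $\lfloor kH'\rfloor$ vanishes to order $k\ve'/2$ at a given point. Hence Lemma \ref{lem-ekl} and $(**)$ show that, for $w\gg0$,
\begin{equation}\label{eq-iso}
\text{a general point $y$ is an isolated base point of }H^0(\lfloor kH'\rfloor)(y,ck\ve').
\end{equation}
We recall that if a graded linear series $V_\bullet$ on a $d$-fold defines birational maps, then the degrees of their images, divided by $k^d$, converge to $\vol(V_\bullet)$ from below \cite{kk}. Intersect an arbitrary section with $n-1$ general sections as in \eqref{eq-iso}. B\'ezout's theorem gives
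\begin{equation}\label{eq-wd}
\wdt(H')\leq C\ve'.
\end{equation}

\step{3} We construct a linear series in two situations, indexed by $e$.
\begin{itemize}
\item[$e=1$:] $\Lambda$ is one of the $\Lambda_i$, $D=0$, and $J=\lceil\rho\ve\rceil$.
\item[$e=0$:] $\Lambda\neq0$ is a pseudo-effective $\R$-divisor which dominates no prime divisor on $Y$, its support $D$ is null, and $J=\rho w$.
\end{itemize}
Put $G=K_Y+tN+D$ and $H'=H+wG+2J\Lambda$. Then $H'$ is admissible.

If $e=0$, let $Z=X\times X$ and $u=1$, and let $\Delta$ be the diagonal. If $e=1$, let $Z=\mathbb P(p_1^*\cO(\Lambda)\oplus p_2^*\cO(\Lambda))$ over $X\times X$, with tautological class $\xi$. The complement of the two sections is a $\mathbb G_m$-torsor, on which $p_2^*\Lambda-p_1^*\Lambda$ has a tautological trivialization $u$. In this case let $\Delta$ be the locus $u=1$ over the diagonal. In both cases put $d=\dim Z=2n+e$ and
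$$V_j=H^0(Y,\lfloor kH'+j\Lambda\rfloor),\qquad V=\sum_{|j|\leq kJ}(V_j\otimes V_{-j})u^j.$$
For $e=0$ the sum is taken inside the rational sections of one line bundle, and we also put $V^+=\sum_jV_j$. As $k$ varies, we get graded linear series which define birational maps.

The space $V$ embeds in $H^0(Z,kM)$, where
$$M=R(p_1^*H+p_2^*H)+2eJ\xi,\qquad R=O(1).$$
For $e=1$ this follows by pushing forward to $X$. For $e=0$ it follows from Step 2, applied to $H'+O(w)D$. The divisor $M$ is ample and $M^d=O(\ve^d)$. Hence $\theta:=\vol(V)/\ve'^d$ is $O(1)$.

We claim that there is $\theta_0(\rho)\to\infty$ such that, for $w\gg0$,
\begin{equation}\label{eq-theta}
\theta\geq\theta_0,\qquad\text{and}\qquad\vol(V^+)\geq\theta_0\,\ve'^n\ \text{ if }e=0.
\end{equation}
All the classes $H'+\frac jk\Lambda$ lie between $\frac12H'$ and $\frac32H'$ for $\pe$. If $e=1$, the sum defining $V$ is direct, so $\theta\geq cJ/\ve'$. Moreover, $\ve'/\ve$ is bounded independently of $\rho$ once $2J\leq w$.

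If $e=0$, fix a component $E$ of $D$. As $\rho\to\infty$, the class $(H'+J\Lambda)/J$ tends to $3\Lambda$ uniformly in $w$, and $\Lambda$ does not dominate $E$. So there is $\delta=\delta(\rho)\to0$ such that the orders along $E$ of the elements of $V_j$ lie in the interval $-j\ord_E\Lambda+[0,\delta kJ]$, up to a shift independent of $j$. At least $|\ord_E\Lambda|/\delta$ of these intervals are pairwise disjoint, and the corresponding $V_j$ form a direct sum. This proves \eqref{eq-theta}.

\step{4} We prove that some nonzero element of $V$ vanishes to order $ck\theta^{1/(n+e)}\ve'$ at a general point of $Z$. In this step we work over $Y\times Y$.

Let $\mathcal E$ be a bundle on $Y$ with a filtration whose graded pieces embed in tensor powers $(\Omega^1_Y)^{\otimes i'}$ with $i'\leq i$. Let $i\leq pw$ and $Q\pe2pH'+iD$. By Lemma \ref{lem-cp}~(2) and \eqref{eq-wd},
\begin{equation}\label{eq-ord}
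\text{a nonzero section of $\mathcal E(Q)$ has order at most $Cp\ve'$ at a very general point.}
\end{equation}

The conormal bundle $\mathcal N$ of $\Delta$ is an extension of $\cO^{\oplus e}$ by $\Omega^1_Y$. If an element of $V$ has order $i$ along $\Delta$, its leading term is a section of $S^i\mathcal N(\lfloor2kH'\rfloor+iD)$. Indeed, the twists $j\Lambda$ and $-j\Lambda$ cancel on $\Delta$, and each derivative raises the order of the pole along $D$ by at most one. By \eqref{eq-ord}, for $l\leq w$, vanishing to order $kl$ along $\Delta$ imposes at most $C(kl)^{n+e}(k\ve')^n$ conditions on $V$. Put $r=\dim V$, which is asymptotic to $\theta(k\ve')^d/d!$. For $l=c\theta^{1/(n+e)}\ve'$, a subspace of dimension at least $r/2$ therefore vanishes to order $kl$ along $\Delta$.

Suppose that the jets of order $m=kl/2$ at a general point separate $V$. Then the wedge product of the $m$-jets of a basis of $V$ is nonzero. Up to a scalar it does not depend on the basis. A basis adapted to $\Delta$ shows that it vanishes to order at least $rkl/4$ along $\Delta$. Now use a basis of pure tensors $(s\otimes s')u^j$. It shows that the wedge product is a power of $u$ times a section over $Y\times Y$. The restriction of this section to $Y\times\{y\}$ is of the kind considered in \eqref{eq-ord}, with $p=rk$ and $i=rm$. For very general $y$ we obtain $rkl/4\leq Crk\ve'$. This contradicts \eqref{eq-theta} for large $\rho$.

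\step{5} Put $l'=l/2^{d+1}$, so that $l'\asymp\ve$. We have $l'^d>\vol(V)$ for large $\rho$, because $d>n+e$. So a general point $z$ is not an isolated base point of $V(z,kl')$. Lemma \ref{lem-ekl} gives a fibration on $Z$, which is $\mathbb G_m$-equivariant if $e=1$. Let $W$ be a very general fiber, and let $\deg W$ be the degree of its image under the map defined by $V$. B\'ezout's theorem gives
\begin{equation}\label{eq-bez}
(kl')^{d-\dim W}\deg W\leq\theta(k\ve')^d.
\end{equation}

If $e=1$, then $W$ is not $\mathbb G_m$-stable. Otherwise an element of some $V_j\otimes V_{-j}$ would vanish to order $kl'$ at a very general point, contrary to \eqref{eq-wd}. Thus in both cases $W$ is generically finite over its image in $X\times X$. By \eqref{eq-iso} we have $\deg W\geq(ck\ve')^{\dim W}$. So \eqref{eq-bez} gives $\dim W\geq n$ for large $\rho$.

Fix a very general $y\in X$. The components of the intersections $W\cap p_2^{-1}(y)$ through general points are the fibers of a fibration on $Z_0=p_2^{-1}(y)$. By equivariance, their images are the fibers of a fibration on $X$. By $(**)$, these images have dimension $0$ or $n$. The same holds for $p_1$. So there are two cases:
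\begin{enumerate}[(a)]
\item up to symmetry, a component $W_y$ of $W\cap p_2^{-1}(y)$ dominates $X$;
\item $\dim W=n$, and both projections $W\to X$ are generically finite.
\end{enumerate}

Case (a) is impossible if $e=0$. Indeed, the other projection then forces $W=X\times\{y\}$. So $V|_W=V^+$, and \eqref{eq-theta} and \eqref{eq-bez} give $c\,\theta\,\theta_0\leq\theta$.

Consider case (a) with $e=1$. Then $W_y$ is a divisor on $Z_0$. It meets the two sections in effective divisors $D_0$ and $D_\infty$, whose difference is linearly equivalent to a nonzero multiple of $\Lambda$. Some member of $|kM|_{Z_0}|$ contains $kl'W_y$. Comparing extreme coefficients in $u$ gives $l'D_0,\,l'D_\infty\pe RH+2J\Lambda$. So the integers $D_0\cdot\gamma$ and $D_\infty\cdot\gamma$ are $O(1/\ve)$, and hence zero for $w\gg0$. Thus $\Lambda$ is a $\Q$-linear combination of null prime divisors.

\step{6} We prove that $L$ is num-effective in case (b). Normalize $W$ and put $R_i=K_W-p_i^*K_X$. This divisor is effective and has bounded denominators. Since $X$ is terminal, it contains all divisors ramified or contracted by $p_i$. By Lemma \ref{lem-center} we have $R_i\pe O(1/\ve)M$ and $M^n\cdot W=O(\ve^n)$. Also $p_i^*N\pe M/w$. We intersect with $p_j^*H^{n-1}$, and we note that $H^{n-1}-w^\nu\gamma$ is a sum of products of nef divisors. It follows that $R_i\cdot p_j^*\gamma$ and $p_i^*N\cdot p_j^*\gamma$ are $O(1/\ve)$. So they vanish for all $i,j$ when $w\gg0$. In particular, $p_1^*N\approx p_2^*N$.

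Let $X_i\to X$ be the finite part of the Stein factorization of $p_i$. It is \'etale over the complement of the null divisors in the smooth locus of $X$. This open set has only countably many finite \'etale covers, and they are rigid. So we may assume that $X_1$ and $X_2$ do not depend on $W$. The birational map $X_1\dashrightarrow X_2$ given by $W$ and its inverse contract only null divisors. By Lemma \ref{lem-dom}~(1), they therefore induce a bijection between the non-null prime divisors.

Composing with the inverse of one such map, we get an algebraic family $\{g_s\}$ of birational self-maps of $X_1$. They permute the non-null prime divisors, and they move a general point over a dense set. A function on $X_1$ with null poles is constant, by its minimal polynomial over $\CC(X)$. So Lemma \ref{lem-null} applies to a resolution $Y_1$ of $X_1$.

At a general member, the tangent vectors of any algebraic family of maps permuting the non-null prime divisors are vector fields with null poles. Hence the families $\{g_s\}$ and $\{g_sg_{s'}^{-1}\}$ both have dimension $n$. A general member of the second family can then be written with a prescribed general $s$, or with a prescribed general $s'$. So this family is generically closed under composition. By Weil's theorem \cite{weil}, it defines an $n$-dimensional connected algebraic group $\mathcal G$ acting on a model of $X_1$ with a dense orbit.

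The wedge product of a basis of ${\rm Lie}\,\mathcal G$ has null poles. It has null zeros too, because $K_{Y_1}\cdot\gamma=0$. So no non-null prime divisor is invariant under ${\rm Lie}\,\mathcal G$, and every such divisor has its center in the dense orbit. Hence regular functions on the orbit are constant. Thus $\mathcal G$ is anti-affine, and the orbit is $\mathcal G$ itself.

Complete $a\colon\mathcal G\to\mathcal G/\mathcal G_{\rm aff}$ equivariantly to a bundle whose fiber is a product of projective lines. Its boundary $Q$ is $a$-ample, and it is nef by Lemma \ref{lem-mu}. We may assume that $Y_1$ dominates this completion and $Y$. Then $Q$ is null on $Y_1$.

Let $L'\in\cD(N)$ be a pseudo-effective $\Q$-divisor, with a positive current $T$ in its class. For divisible $m$ and $b\geq1$, consider
$$a_*\bigl(\cO(K_{Y_1}+mL'+bQ)\otimes\mathcal J(mT)\bigr).$$
By Nadel vanishing and strong openness \cite{gz}, this sheaf has the vanishing required in Theorem \ref{thm-known}~(6), and its rank is a nonzero polynomial in $b$ of degree at most $n$. So $K_{Y_1}+mL'+bQ$ is num-effective for some $b\leq n+1$. It is null, so it lies in the cone spanned by the finitely many null prime divisors. This cone is closed, and hence it contains $L'$. Since $L$ is a limit of such classes $L'$, it is num-effective on $Y_1$, and therefore on $Y$.

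\step{7} We may now assume that case (b) never occurs. Steps 3--5 with $e=1$ show that every $\Lambda_i$ is a combination of null prime divisors. So $L$ is one too. After subtracting effective divisors, we may assume that $L$ dominates no prime divisor on $Y$. If $L\not\equiv0$, then Steps 3--5 with $e=0$ and $\Lambda\equiv L$ give a contradiction. Hence $L\equiv0$.
\end{proof}

\begin{cor}\label{cor-num}
Let $Y\to S$ be a fibration, and let $N$ be a nef $\Q$-divisor on $Y$ such that $H_S\preceq N$ and $N|_F$ is of adjoint type. Then every $L\in\cD(N)$ which dominates $N$ is num-effective.
\end{cor}

\begin{proof}
We may assume that $N$ is not big. The reduction of $N|_F$ defines a fibration $Y\dashrightarrow S'$ with $H_{S'}\preceq N$. By Lemma \ref{lem-adj}~(4), $N$ is tame on its fiber. For small $\delta>0$, the class $L-\delta H_{S'}\in\cD(N)$ is pseudo-effective. Apply Theorem \ref{thm-hered} and Proposition \ref{prop-desc}~(1).
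\end{proof}

\section{Group actions on generalized Calabi--Yau pairs}\label{sec4}

In this section, a {\em CY pair} is a generalized lc $\Q$-pair $(F,B,\M)$ with $K_F+B+\M_F\sim_\Q0$. We say that a variety has {\em homogeneous Albanese morphism} if it carries an action as in Lemma \ref{lem-mu}. The next lemma adapts the method of \cite{cao}.

\begin{lem}\label{lem-hom}
Let $(F,B,\M)$ be a $\Q$-factorial CY pair, and let $(F,B_1,\M_1)$ be a generalized klt pair such that $Q=K_F+B_1+\M_{1,F}$ is nef. Let $a\colon F\to\cA$ be the Albanese morphism. Assume that an $a$-ample class $H$ is nef whenever $H+sQ$ is nef for some $s\geq0$. Then $a$ is homogeneous.

In particular, $a$ is homogeneous if $(F,B,\M)$ is generalized klt.
\end{lem}

\begin{proof}
By Lemma \ref{lem-cp}, every line bundle in a tensor power of the cotangent bundle of a resolution has anti-pseudo-effective trace on $F$. So nonzero holomorphic forms have no divisorial zeros on $F$. As in Lemma \ref{lem-null}, a basis of the holomorphic $1$-forms is generically independent. Hence $a$ is surjective and smooth in codimension one on $F$. Its Stein factorization is \'etale, so its fibers are connected. Let $d$ be their general dimension, which we may assume positive. Put $q=\dim\cA$, and let $\Theta$ be ample on $\cA$.

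Every pseudo-effective $a$-ample class $H$ is nef. Indeed, $H+\delta\Theta$ is big for $\delta>0$, so it contains a divisor $E\geq0$. For small $\delta'>0$, the class $Q+\delta'E$ is a generalized klt adjoint class which is positive on rational curves. It is nef by the cone theorem, and so $H+\delta\Theta$ is nef by hypothesis.

Let $H$ be $a$-ample and Cartier, and let $0\neq\cV\subset a_*\cO(H)$. We apply Lemma \ref{lem-wronsk} on a resolution. Wedging with the volume form of $\cA$ embeds $\mathcal F^*$ in $\Omega^{q+1}$, so the trace of $\cL$ is anti-pseudo-effective. Therefore
\begin{equation}\label{eq-nef}
H-a^*c_1(\cV)/\rk\cV\quad\text{is pseudo-effective, and hence nef.}
\end{equation}
Subtract from an ample divisor the limit \eqref{eq-rr}. By \eqref{eq-nef}, the result is a nef and $a$-ample $\Q$-divisor $\tilde H$, and $\tilde H^{d+1}\Theta^{q-1}=0$. For large divisible $k$, put $\mathcal R_k=a_*\cO(k\tilde H)$. If we expand the nonnegative number $(k\tilde H-a^*c_1(\cV)/\rk\cV)^{d+1}\Theta^{q-1}$, we see that every subsheaf $\cV\subset\mathcal R_k$ has nonpositive $\Theta$-degree.

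By hypothesis $k\tilde H-Q$ is nef. So Kawamata--Viehweg vanishing shows that Theorem \ref{thm-known}~(6) applies to $\mathcal R_k$. For an ample $L$ on the dual of $\cA$, with its isogeny $\phi_L$ to $\cA$, we have
$$\chi(\widehat{\mathcal R}_k\otimes L^m)=h^0(\phi_{L^m}^*\mathcal R_k\otimes L^m)/h^0(L^m).$$
The sheaves $\phi_{L^m}^*\mathcal R_k$ have nonpositive maximal slope for $\phi_L^*\Theta$. So the right hand side is bounded, by the Le Potier--Simpson estimate \cite[Section 3.3]{hl}. Thus $\widehat{\mathcal R}_k$ has finite support, and $\mathcal R_k$ is a homogeneous vector bundle \cite{mukai}. Such bundles carry flat connections compatible with morphisms and tensor products \cite[Corollary 3.10]{simpson}. Hence the translation action of $\CC^q$ lifts to $F={\rm Proj}\bigoplus_k\mathcal R_k$, and ${\rm Aut}^0(F)$ maps onto $\cA$.
\end{proof}

\begin{lem}\label{lem-strata}
Let $(F,B,\M)$ be a $\Q$-factorial generalized dlt CY pair, and let $a\colon F\to\cA$ be a morphism to an abelian variety. Assume that $\lfloor B\rfloor\neq0$. If an $a$-nef class $H$ is nef on every minimal generalized lc center, then $H$ is nef.
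\end{lem}

\begin{proof}
By adjunction, small $\Q$-factorialization, and induction on $n=\dim F$, the class $H$ is nef on $\lfloor B\rfloor$. After adding a small ample class, we may assume that $H$ is $a$-ample and ample on $\lfloor B\rfloor$. Suppose that $H$ is not nef. For $\Theta$ ample on $\cA$, there is $s>0$ such that $H'=H+s\Theta$ is nef but not ample. Note that $H'$ is positive on all rational curves.

If $H'$ is not big, then $(K_F+mH')\cdot H'^{n-1}\leq-\lfloor B\rfloor\cdot H'^{n-1}<0$. But for large $m$ the class $K_F+mH'$ is $a$-ample, and hence nef by the cone theorem. This is a contradiction.

If $H'$ is big, write $H'\equiv2A+E$ with $A$ ample and $E\geq0$. For small $\delta>0$ there is an effective $\Delta\equiv B+\M_F+\delta(A+E)$ such that $(F,\Delta)$ is klt outside $\lfloor B\rfloor$. Then $K_F+\Delta\equiv\delta(H'-A)$ is negative on an $H'$-trivial extremal ray. By \cite[Theorem 1.1]{fujino}, this ray comes from $\lfloor B\rfloor$ or is spanned by a rational curve. Both are impossible.
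\end{proof}

Call an lc $\Q$-pair $(F,B)$ {\em saturated} if $N=-(K_F+B)$ is nef and, on smooth models, the canonical divisor plus $tN$ is pseudo-effective for $t\gg0$. Then $N$ is of adjoint type by Lemma \ref{lem-adj}~(2). Also, $N$ dominates the boundary of every $\Q$-factorial crepant model on which that boundary is effective.

\begin{prop}\label{prop-group}
Let $(F,B)$ be saturated. Then one of the following holds.
\begin{enumerate}[(1)]
\item There is a fibration $F\dashrightarrow S$ with $\dim S>0$ and $H_S\preceq N$, whose fiber has a saturated model $(F^*,B^*)$ with $-(K_{F^*}+B^*)\approx N|_{F^*}$.
\item A smooth model of $F$ has homogeneous Albanese morphism, and $N$ is dominated by a class on it with $\mu=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\overline N$ be the b-divisor defined by $N$, so that $(F,B,\overline N)$ is a CY pair.

\step{1} Replace $(F,B)$ by a $\Q$-factorial dlt model. Choose a $\Q$-divisor $\Delta\geq0$ with support $\lfloor B\rfloor$ such that $N-\Delta$ is pseudo-effective. For small rational $\delta>0$, the generalized pair $(F,B-\delta\Delta,(1+\delta)\overline N)$ is generalized klt, with adjoint divisor $\delta(N-\Delta)$. An MMP gives a minimal model $F'$ and a decomposition
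$$N-\Delta=Q+\Sigma,\qquad Q\text{ nef on }F',\quad\Sigma=N_\sigma(N-\Delta),$$
on a common resolution. The induced pair $(F',B',\overline N)$ is a crepant CY pair. Let $N'$ be the trace of $\overline N$ on $F'$. Then $N'-N$ is effective and supported in $\Sigma$, so $N'\approx N$.

We choose the dlt model and $\Delta$ so that $\nu(Q)$ is minimal. We claim that $Q$ then dominates no lc place $E$. Otherwise, let $\tau>0$ be maximal with $Q-\tau E$ pseudo-effective. On a dlt model of $(F',B',\overline N)$ containing $E$, a multiple of $Q-\tau E$ is an adjoint class at a pseudo-effective threshold. By \cite[Proof of Theorem 3.5, Step 2]{has}, it is numerically trivial on the fibers of a Mori fiber space on which $E$ is relatively ample. So $\tau$ is rational.

Extract $E$ on a dlt model of $(F,B)$, and replace $\Delta$ by $\Delta+(\tau+\ord_E\Sigma)E$. Let $Q_2$ be the new nef part. By the minimality of $N_\sigma$, we have $Q-Q_2\geq\tau E$. If $\nu(Q_2)=\nu(Q)$, then $E\preceq Q\preceq Q_2$ by Lemma \ref{lem-dom}, contrary to the choice of $\tau$. So $\nu(Q_2)<\nu(Q)$, which proves the claim.

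\step{2} Apply Lemma \ref{lem-adj}~(1) repeatedly. We get a fibration $F'\dashrightarrow Z$, with $Z$ smooth, such that $Q$ descends to $Z$ and $K_Z+tQ$ is pseudo-effective. We show that every lc place $E$ dominates $Z$. If $E$ is vertical, then pulling back top forms gives $\cO(K_Z+E)\subset\Omega^{\dim Z}(\log E)$ on a log resolution. Take a dlt model of $(F',B',\overline N)$ containing $E$. By Lemma \ref{lem-cp}, the trace of $K_Z+E$ on it is anti-pseudo-effective. So $E\pe tQ$, contrary to Step 1.

\step{3} If $\lfloor B\rfloor=0$, then Lemma \ref{lem-hom} applies to $F$ and gives (2), since $N\pe-K_F$. Otherwise, let $W$ run through small $\Q$-factorializations of the minimal centers of a dlt model of $(F',B',\overline N)$. Each carries a generalized klt CY pair. By Lemma \ref{lem-hom}, we have a map $\mu_W$ as in Lemma \ref{lem-mu}.

Suppose that $\mu_W(Q|_W)=0$ for all $W$. Let $H$ be ample over $\Alb(F')$, with $H+sQ$ nef. Then $H|_W$ is nef by Lemma \ref{lem-mu}~(2), and $H$ is nef by Lemma \ref{lem-strata}. So Lemma \ref{lem-hom} applies to $F'$. As $N\pe-K_{F'}$, we obtain (2) on an equivariant resolution.

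\step{4} Suppose that $\eta=\mu_W(Q|_W)\neq0$ for some $W$. We may take $\eta$ semi-ample, and $Q|_W-\eta$ is nef by Lemma \ref{lem-mu}~(2). Take an lc place $E$ with center $W$. It dominates $Z$, and $\eta$ is trivial on the general fibers of $E\dashrightarrow Z$. So $\eta$ defines a semi-ample divisor on a generically finite Galois cover of $Z$, and $Q-\eta$ is nef there. Summing the conjugates, we get a nonzero semi-ample class $\eta_Z$ on a model of $Z$ such that $cQ-\eta_Z$ is nef for some $c$. Thus $\eta_Z$ is trivial on $Q$-trivial curves. It therefore defines a morphism $F'\to S$ with $\dim S>0$ and $H_S\preceq N$.

The fiber carries a CY pair with nef part $\overline N$. Take a dlt model, multiply the nef part by $1+\delta$, and run an MMP. We get an lc pair $(F^*,B^*)$ such that $N^*=-(K_{F^*}+B^*)$ is nef and $N\pe N^*\pe N'$ on the fiber. This is (1).
\end{proof}

\begin{lem}\label{lem-equiv}
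Let an anti-affine group $G$ act on a smooth variety $Y_0$, and let $L$ be a nef $\Q$-divisor on a model of $Y_0$. Assume that, on every smooth equivariant model over $Y_0$, the $\Q$-linear equivalence class of the trace of $L$ is $G$-invariant. Then $L$ descends to a smooth equivariant model.
\end{lem}

\begin{proof}
Let $L$ descend to the blow-up of an ideal $I$, and let $Y_1$ be an equivariant log resolution of $\sum_{g\in G}gI$. Then $L$ descends to a model $\pi\colon Y\to Y_1$ which is an isomorphism outside a closed set containing no orbit. Write $L=L_1-\Xi$, where $L_1$ is the trace on $Y_1$. By the negativity lemma, $\Xi$ is effective and its support is a union of fibers of $\pi$. No curve has all its translates inside that closed set, so $L_1$ is nef.

Suppose that $\pi({\rm Supp}\,\Xi)$ meets an orbit $O$. Let $\overline O$ be an equivariant resolution of its closure. The divisor $\Xi$ meets the strict transform of $O$ and does not contain it. As $L_1-\Xi$ is nef, Izumi's inequality shows that $L_1|_{\overline O}$ dominates the exceptional divisor over some point of $O$. By homogeneity it has positive width. By Lemma \ref{lem-width}, it dominates the members of a pencil. These are $G$-stable by Lemma \ref{lem-mu}~(3), which is impossible since $O$ is dense. Hence $\Xi=0$.
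\end{proof}

\section{Proof of main results}\label{sec5}

\subsection{Non-vanishing theorem}

\begin{thm}\label{thm-rel}
Let $Y\to S$ be a fibration, and let $L$ be a nef $\Q$-divisor on $Y$. Let $(F,B)$ be an lc $\Q$-pair on a model of the fiber, with $N=-(K_F+B)$ nef. Assume that there are $\lambda>1$ and an effective $\Q$-divisor $\Xi$ on a smooth model over $F$ such that
\begin{itemize}
\item $L|_F\sim_\Q N-\Xi$, and $N-\lambda\Xi$ is nef;
\item $\lambda\ord_E\Xi\leq a(E,F,B)$ for all prime divisors $E$ over $F$.
\end{itemize}
Then $L^+=L+H_S$ is $\Q$-linearly equivalent to an effective $\Q$-divisor.
\end{thm}

\begin{proof}
We use induction on $\dim F$. If $\dim F=0$, then $L^+$ is big. The conclusion descends along generically finite morphisms. So we make generically finite base changes, without comment, in order that the objects constructed on a fiber are defined over the function field of the base. Note that $\Xi\preceq N\approx L|_F$.

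\step{1} We reduce to the case where $(F,B)$ is saturated. Passing to a crepant model, we may assume that $F$ is $\Q$-factorial and terminal. Suppose that $K_F+tN$ is never pseudo-effective. After an $N$-trivial MMP, there is a Mori fiber space $F\to Z$ such that $N$ is the pullback of a nef divisor $N_Z$. The divisor $\Xi$ is vertical over $Z$.

On an equidimensional model over a smooth base, a relatively nef vertical divisor is a pullback. So $\Xi$ descends to $\Xi_Z\geq0$ on a model of $Z$, and $L$ descends to a nef $\Q$-divisor on a fibration over $S$ with fiber $Z$. By the second hypothesis, the discriminant b-divisor of $(F,B)\to Z$ plus $\lambda\overline{\Xi_Z}$ has coefficients at most one. Choose a general member of the moduli part, using Theorem \ref{thm-known}~(4). We get an lc pair $(Z,B_Z)$ with $K_Z+B_Z\sim_\Q-N_Z$ which satisfies the hypotheses with $\Xi_Z$. So the induction applies.

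From now on $(F,B)$ is saturated. On smooth models of $F$, define $\Gamma$ by $K+\Gamma=K_F+B+\Xi$. Since $F$ is terminal, we have $\Gamma\leq B+\Xi$. Writing $\Gamma^+$ for the positive part, we get
\begin{equation}\label{eq-gamma}
K+\Gamma+L\sim_\Q0,\qquad\Gamma^+\preceq L.
\end{equation}

\step{2} Apply Proposition \ref{prop-group} repeatedly, with base changes, until case (2) occurs. We obtain a generically finite morphism $Y'\to Y$ and a fibration $Y'\to S'$ with fiber $F'$. We have $H_{S'}\preceq L^+$ by Lemma \ref{lem-dom}~(2), so we may assume that $\dim F'>0$. The divisor $L|_{F'}$ is of adjoint type, and \eqref{eq-gamma} holds on $F'$.

An anti-affine group $G$ acts on a smooth model of $F'$, and the traces of $L$ on the equivariant models over it have $\mu=0$. By Lemma \ref{lem-equiv}, we may assume that $L$ descends to such a model, again denoted by $F'$. By \eqref{eq-gamma} and Lemma \ref{lem-mu}, first $\Gamma^+$ and then $\Gamma^+-\Gamma$ have $\mu=0$. So $\Gamma$ is $G$-stable, and $L|_{F'}$ is $G$-linearized.

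\step{3} We extend an action to $Y'$. Call an object over $\overline{\CC(S')}$ {\em constant} if it is defined over $\CC$. Replace $G$ by an anti-affine subgroup mapping onto the largest constant abelian subvariety of $\Alb(F')$. Let $\cA=G/G_{\rm aff}$, which is constant, and let $T$ be the maximal torus of $G$. The extension $G$ associates to every character $\chi$ of $T$ a class $P_\chi\in\Pic^0(\cA)$. We claim that these classes are constant.

Since $K_{F'}+tL$ is pseudo-effective, $L$ is positive on the general orbit closure of each nontrivial one-parameter subgroup of $T$. So the weights of $L$ at the $T$-fixed points span the rational characters of $T$. Each such weight $\chi$ occurs at a point $x$ fixed by $G_{\rm aff}$, and the pullback of $L$ by $\cA\to Gx$ is $P_\chi$, up to sign. As $L$ is nef on $Y'$, a nonzero multiple of $P_\chi$ extends to a pseudo-effective divisor on $\cA\times S'$. Pullback by multiplication by $m\neq0$ on $\cA$ multiplies its correspondence component by $m$, and leaves the rest of its numerical class unchanged. So that component is zero, and the claim follows.

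By \cite{brion}, $G$ is the fiber product over $\cA$ of the semi-abelian variety given by the $P_\chi$ and a quotient of the universal vector extension. So $G$ is a quotient of a constant anti-affine group with the same $T$ and $\cA$. We replace $G$ by that group. It acts birationally on $Y'$ over $S'$, and hence regularly on a smooth projective model \cite{weil,brion-model}. We may assume that this model maps to $S'$ and that its fiber dominates $F'$. Vertical prime divisors on it are $G$-stable, so the traces of $L$ are linearized by \eqref{eq-gamma}. By Lemma \ref{lem-equiv}, we may assume that $G$ acts on $Y'$ and that $L^+$ is linearized on $Y'$.

\step{4} Let $v$ be a primitive one-parameter subgroup of $T$. The action of $v$ makes $Y'$ birational to a product with $\mathbb G_m$. Let $E_v$ be the prime divisor over $Y'$ at the origin of this factor. It is $G$-invariant, so we may assume that it lies on $Y'$. Then it is pointwise fixed by $v$, and taking limits gives a map $q\colon Y'\dashrightarrow E_v$.

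For a linearized divisor $P$, let $w_v(P)$ be its weight at $E_v$, normalized so that $w_v(D)=\ord_{E_v}D$ for $G$-stable $D$. Put $w_v=w_v(L^+)=w_v(L)$. Let $E$ be the prime divisor over $F$ determined by $E_v$. Since $w_v(-K_{Y'})=1$, we have
\begin{equation}\label{eq-weight}
w_v=1-\ord_{E_v}\Gamma=a(E,F,B)-\ord_E\Xi\geq(1-\lambda^{-1})\,a(E,F,B)\geq0.
\end{equation}

For a line bundle $P$ linearized for $v$, the flow of $v$ gives a rational section of $P-q^*(P|_{E_v})$. Its divisor $D_v(P)$ is additive in $P$. If $P$ is sufficiently ample, every section of $P|_{E_v}$ extends to a section of $P$ of the same weight, so $D_v(P)\geq0$. Passing to the limit, we get
\begin{equation}\label{eq-flow}
L^+\sim_\Q q^*(L^+|_{E_v})+D_v,\qquad D_v\geq0,\quad\ord_{E_{-v}}D_v=w_v+w_{-v}.
\end{equation}
The last equality is read off on a general orbit closure.

\step{5} Suppose that $w_v=0$ for some $v$. By \eqref{eq-weight}, $E$ is an lc place of $(F,B)$ and $\ord_E\Xi=0$. Extract $E$ on a dlt model. By adjunction, the pair $(E,B_E)$ and $\Xi|_E$ satisfy the hypotheses of the theorem, for the restriction of $L$ to the corresponding divisor over $Y$ and the Stein factorization of its map to $S$. By induction, $L^+|_{E_v}$ has an effective multiple. So does $L^+$, by \eqref{eq-flow}.

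\step{6} Suppose that $w_v>0$ for all $v$. This includes the case where $T$ is trivial. Since $v\mapsto w_v$ is the support function of a rational polytope, $w_v\geq c|v|$ for some $c>0$.

Consider effective $\R$-divisors $D\equiv L^+-\eta H_{S'}$ with $\eta>0$. They exist by Corollary \ref{cor-num}. Their horizontal components are dominated by $L$ on $F'$, so $D$ is $G$-stable by Lemma \ref{lem-mu}~(3). Hence $P=D-L^++\eta H_{S'}$ is numerically trivial and linearized. It has the same weight $\chi(D)$ at all $T$-fixed points, and
$$\ord_{E_v}D=w_v+\langle v,\chi(D)\rangle.$$
Thus the set $\Pi$ of all $\chi(D)$ is convex and bounded.

By \eqref{eq-flow}, for $0<\eta\ll\delta<1$ the class
$$L^+-(1-\delta)(w_v+w_{-v})E_{-v}-\eta H_{S'}$$
lies in $\cD(L^+)$ and dominates $L^+$. It is num-effective by Corollary \ref{cor-num}. For small $\delta$, this gives a point $\chi\in\Pi$ with $\langle v,\chi\rangle\leq-c|v|/2$. Since this holds for every $v$, we have $0\in\Pi$.

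Choose $D$ with $\chi(D)=0$. Then $P$ is $\R$-linearly trivial on a closed orbit in $F'$. The image of $\Alb(F')$ in $\Alb(Y')$ is constant, so this orbit maps onto a translate of it. Therefore $P|_{F'}\sim_\R0$, and $P$ is the pullback of a numerically trivial class on $S'$. Now $L^+\sim_\R D+(\eta H_{S'}-P)$, and the last term is the pullback of a big divisor. As $L^+$ is a $\Q$-divisor, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-good}]
Let $(X',B',\M)$ be a $\Q$-factorial dlt model of a good minimal model. Write $K_{X'}+B'+\M_{X'}\sim_\R H$, where $H$ is ample on the base of a contraction $X'\to S$. Take a common log resolution $Y$ to which $\M$ descends. Let $B_Y$ be the birational transform of $B$ plus the reduced exceptional divisor over $X$. Then
$$K_Y+B_Y+\M_Y\sim_\R H+E$$
with $E\geq0$. The divisor $E$ contains every prime divisor which is exceptional over $X'$ and is not a generalized lc place of $(X',B',\M)$.

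Put $\Xi=\M_{X'}-\M_Y\geq0$. Since $(X',B',(1+\delta)\M)$ is generalized lc for small $\delta>0$, the divisor $\Xi$ contains no generalized lc place. So ${\rm Supp}\,\Xi\subset{\rm Supp}\,E$. The divisor $K_X+B+\alpha\M_X$ is $\R$-linearly equivalent to the pushforward of $H+E+(\alpha-1)\M_Y$. It therefore suffices to prove that
\begin{equation}\label{eq-goal}
\M_Y+\eta\,\Xi+\eta H\text{ is $\R$-linearly equivalent to an effective divisor for all }\eta>0.
\end{equation}

Since $\M$ is NQC, the pair $(B',\M)$ is a convex combination of rational data with the same properties, each with an adjoint divisor pulled back from an ample $\Q$-divisor on $S$. Compare \cite[Proof of Proposition 3.4]{has}. The divisor in \eqref{eq-goal} is linear in these data, so we may assume that they are rational.

For large $c$, run an MMP for $K_{X'}+B'+(1+\delta)\M_{X'}+cH$. It is an MMP over $S$. It ends with a model $X''$ on which $N=\M_{X''}+c'H$ is nef for some rational $c'>0$. Put $\Xi''=\M_{X''}-\M_Y$. Then $0\leq\Xi''\leq\Xi$, and $\ord_P\Xi''\leq a(P,X'',B'')$ for all prime divisors $P$ over $X''$. On the fiber, $N\sim_\Q-(K_{X''}+B'')$. For rational $\eta\in(0,1)$, apply Theorem \ref{thm-rel} to the nef divisor
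$$L=(1-\eta)\M_Y+\eta N=\M_Y+\eta\,\Xi''+\eta c'H,$$
with $(1-\eta)\Xi''$, $\lambda=1/(1-\eta)$ and $H_S=\eta H$. Since $\eta$ is arbitrarily small, we get \eqref{eq-goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By \cite[Theorem 4.4]{has}, we may assume that $t=1$. Replace $A$ by a general member of its $\R$-linear system. Then $(X,B+A,\M)$ has a good minimal model by Theorem \ref{thm-known}~(2), and Theorem \ref{thm-good} applies. The last assertion holds because a nonempty rational polyhedron has a rational point.
\end{proof}

\subsection{Optimality of the range}

We use the cone construction of \cite[Theorem 5.3]{has}.

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
Let $p,p'$ be points of an elliptic curve such that $p-p'$ is not torsion. Let $V=\mathbb P(\cO\oplus\cO(-p))$, with negative section $C$ and fibers $F_p$, $F_{p'}$. Then $N=-(K_V+C)\sim C+F_p$ is nef and big, and $N\cdot C=0$. Choose an integer $m\geq1$ with $s=(t-1)/(m+1)<1$. The divisor $H=N+mF_{p'}$ is ample.

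Let $f\colon Y=\mathbb P_V(\cO\oplus\cO(-H))\to V$, and let $\pi\colon Y\to X$ contract the negative section $T$. Then $T+f^*H$ is the pullback of an ample divisor $A_0$. Put $B=\pi_*f^*C$ and $\M=\overline{f^*N}$. The pair $(X,B,\M)$ is generalized lc, and $K_X+B+\M_X\sim-A_0$. For $A=(1-s)A_0$, we have
$$K_X+B+A+t\M_X\sim_\R\pi_*f^*D,\qquad D=sm(C+F_p-F_{p'}).$$
This divisor is pseudo-effective, since $D+\delta H$ is big for all $\delta>0$.

Suppose that it is $\R$-linearly equivalent to an effective divisor. The birational transform of that divisor on $Y$ is $\R$-linearly equivalent to $f^*D+jT$ for some $j\geq0$. Restricting to $T$, we get an effective $D'\sim_\R D-jH$. Intersecting with $N$ gives $j=0$. Then $D'\equiv smC$, and $D'=smC$ because $C^2<0$. So $p-p'$ is torsion, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bfmt} B.~Bakker, S.~Filipazzi, M.~Mauri, J.~Tsimerman, Baily--Borel compactifications of period images and the b-semiampleness conjecture, arXiv:2508.19215.

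\bibitem{bz} C.~Birkar, D.-Q.~Zhang, Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs, Publ. Math. IH\'ES {\bf123} (2016).

\bibitem{bj} H.~Blum, M.~Jonsson, Thresholds, valuations, and K-stability, Adv. Math. {\bf365} (2020).

\bibitem{bdpp} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, T.~Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. {\bf22} (2013).

\bibitem{brion} M.~Brion, Anti-affine algebraic groups, J. Algebra {\bf321} (2009).

\bibitem{brion-model} M.~Brion, On models of algebraic group actions, Proc. Indian Acad. Sci. Math. Sci. {\bf132} (2022).

\bibitem{cp} F.~Campana, M.~P\u{a}un, Foliations with positive slopes and birational stability of orbifold cotangent bundles, Publ. Math. IH\'ES {\bf129} (2019).

\bibitem{cao} J.~Cao, Albanese maps of projective manifolds with nef anticanonical bundles, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf52} (2019).

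\bibitem{caopaun} J.~Cao, M.~P\u{a}un, Jet estimates and canonical non-vanishing -- a survey, arXiv:2612.21064.

\bibitem{dem} J.-P.~Demailly, Regularization of closed positive currents and intersection theory, J. Algebraic Geom. {\bf1} (1992).

\bibitem{ekl} L.~Ein, O.~K\"uchle, R.~Lazarsfeld, Local positivity of ample line bundles, J. Differential Geom. {\bf42} (1995).

\bibitem{fujino} O.~Fujino, Fundamental theorems for the log minimal model program, Publ. Res. Inst. Math. Sci. {\bf47} (2011).

\bibitem{fh} O.~Fujino, K.~Hashizume, Adjunction and inversion of adjunction, arXiv:2105.14531.

\bibitem{gkp} D.~Greb, S.~Kebekus, T.~Peternell, Movable curves and semistable sheaves, Int. Math. Res. Not. (2016).

\bibitem{gz} Q.~Guan, X.~Zhou, A proof of Demailly's strong openness conjecture, Ann. of Math. {\bf182} (2015).

\bibitem{hacon} C.~D.~Hacon, A derived category approach to generic vanishing, J. Reine Angew. Math. {\bf575} (2004).

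\bibitem{hanliu} J.~Han, W.~Liu, On numerical nonvanishing for generalized log canonical pairs, Doc. Math. {\bf25} (2020).

\bibitem{has} K.~Hashizume, Non-vanishing theorem for generalized log canonical pairs with a polarization, arXiv:2012.15038, version of December 2020.

\bibitem{huliu} Z.~Hu, J.~Liu, Existence of the minimal model program for log canonical generalized pairs, arXiv:2603.03817.

\bibitem{hl} D.~Huybrechts, M.~Lehn, {\em The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem{kk} K.~Kaveh, A.~G.~Khovanskii, Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory, Ann. of Math. {\bf176} (2012).

\bibitem{laz} R.~Lazarsfeld, {\em Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{lmptx} V.~Lazi\'c, S.~Matsumura, T.~Peternell, N.~Tsakanikas, Z.~Xie, The nonvanishing problem for varieties with nef anticanonical bundle, arXiv:2202.13814.

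\bibitem{lehmann} B.~Lehmann, Numerical triviality and pullbacks, arXiv:1109.4382.

\bibitem{lixu} Z.~Li, J.~Xu, Automorphism groups and homogeneous fibrations on projective varieties with nef anticanonical divisors, arXiv:2609.09976.

\bibitem{mw} S.~Matsumura, J.~Wang, Structure theorem for projective klt pairs with nef anti-canonical divisor, arXiv:2105.14308.

\bibitem{mukai} S.~Mukai, Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves, Nagoya Math. J. {\bf81} (1981).

\bibitem{muller} N.~M\"uller, Two non-vanishing results concerning the anti-canonical bundle, arXiv:2305.19109.

\bibitem{oa-ab} OpenAI, Log abundance in characteristic zero, preprint (2026), github.com/openai/math.

\bibitem{oa-mm} OpenAI, Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs, preprint (2026), github.com/openai/math.

\bibitem{oa-anti} OpenAI, Anticanonical nonvanishing from smooth semipositivity, preprint (2026), github.com/openai/math.

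\bibitem{simpson} C.~Simpson, Higgs bundles and local systems, Publ. Math. IH\'ES {\bf75} (1992).

\bibitem{tx} N.~Tsakanikas, L.~Xie, Remarks on the existence of minimal models of log canonical generalized pairs, arXiv:2301.09186.

\bibitem{weil} A.~Weil, On algebraic groups of transformations, Amer. J. Math. {\bf77} (1955).

\end{thebibliography}

\end{document}
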